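\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\F}{\mathbb F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\PG}{PG}
\numberwithin{equation}{section}
\title{The Bruen--Thas conjecture holds in $\PG(3,q)$\\
for all sufficiently large prime powers $q$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The Bruen--Thas conjecture says that any set of more than $q^2-q+2$
pairwise skew lines of $\PG(3,q)$ extends to a spread. It is known to
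fail for $q=7$. We prove it for all but finitely many prime powers $q$,
with no restriction on the characteristic, and describe the uncovered
points in the extremal case. For every $q$ we show that a partial spread
of deficiency at most $(q+1)/18$ extends to a spread. For square $q$, the
published bounds reach only deficiencies of order $\sqrt q$. The proof
adapts the combination of moment identities and incidence counts used by
Ferguson and Iosevich for Fuglede's conjecture in $\F_{11}^3$.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Our purpose is to prove the conjecture of Bruen and Thas on maximal
partial spreads for all but finitely many prime powers $q$. Throughout,
$\PG(3,q)$ is the projective space of dimension three over the field
$\F_q$.

The problem comes from the theory of finite planes. A \emph{partial
spread} is a set of pairwise skew lines of $\PG(3,q)$. It is a
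\emph{spread} if its lines cover every point, in which case it has
$q^2+1$ lines and defines a translation plane of order $q^2$. A partial
spread with $q^2+1-\delta$ lines has \emph{deficiency} $\delta$, and its
$\delta(q+1)$ uncovered points are its \emph{holes}. We call it
\emph{maximal} if $\delta>0$ and no line can be added. The question is how
small the deficiency of a maximal partial spread can be.

Bruen \cite{Bruen} constructed maximal partial spreads with $q^2-q+2$
lines, hence with $\delta=q-1$, for odd $q\ge5$. Bruen and Thas \cite{BT}
and Freeman \cite{Freeman} did so for even $q\ge8$. Bruen and Thas
conjectured in 1976 that no larger example exists. Heden \cite{Heden}
found a counterexample with $45$ lines in $\PG(3,7)$, and Blokhuis,
Brouwer, and Wilbrink \cite{BBW} classified the examples of that size.
The conjecture was verified for $q=9$ by computer \cite{HFMP}. See
\cite{HedenSurvey} for a survey.

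The published bounds for general $q$ are much weaker. Mesner
\cite{Mesner} proved $\delta\ge\sqrt q+1$. Bruen \cite{Bruen} observed
that, in a plane containing no line of a maximal partial spread, the
holes form a nontrivial blocking set of size $q+\delta$. For prime $q$,
Blokhuis's theorem on blocking sets \cite{Blokhuis} therefore gives
$\delta\ge(q+3)/2$. Subfields obstruct this argument. When $q$ is a
square, a Baer subgeometry $\PG(3,\sqrt q)$ has exactly the plane
intersection numbers required of the holes for $\delta=\sqrt q+1$.
Blokhuis and Metsch \cite{BM} excluded this one configuration for $q>4$.
Metsch and Storme \cite{MS} showed that, for square $q$ and small
$\delta$, the holes would have to form a union of at least two Baer
subgeometries. The lower bound for square $q$ thus remained of order
$\sqrt q$.

Our starting point is a recent paper on another subject. Ferguson and
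Iosevich \cite{FI} prove Fuglede's conjecture in $\F_{11}^3$ by setting
two kinds of information against each other. Prescribed plane
occupancies make the moments of a point set vanish in the field, while
integer incidence counts prevent sets from lying on curves of low degree.
We use the same opposition. The moments of degree $q-1$ of the holes
vanish, and this forces the holes onto curves and surfaces of small
degree. A weighted incidence count then shows that the relevant curves
are lines. In place of the finite enumerations of \cite{FI} we use
Hilbert functions, which makes the argument uniform in $q$. Moments also
enter the recent proofs of the cylinder conjecture over prime fields by
Sziklai \cite{Sziklai} and by Deng, Li, and Zhang \cite{DLZ}. We use no
result from these three papers.

Our main results are the following.

\begin{theorem}\label{main:BT}
There is a constant $q_0$ such that, for every prime power $q\ge q_0$,
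every partial spread of $\PG(3,q)$ with more than $q^2-q+2$ lines is
contained in a spread. Hence the largest maximal partial spreads of
$\PG(3,q)$ have exactly $q^2-q+2$ lines.
\end{theorem}

\begin{theorem}\label{main:extremal}
Let $q\ge q_0$. The holes of a maximal partial spread with $q^2-q+2$
lines are obtained from the union of $q+1$ pairwise skew lines by
deleting the points of two common transversals.
\end{theorem}

\begin{theorem}\label{main:explicit}
For every prime power $q$, every partial spread of $\PG(3,q)$ of
deficiency at most $(q+1)/18$ is contained in a spread.
\end{theorem}

Heden's example shows that some lower bound on $q$ is necessary in
Theorem~\ref{main:BT}. We do not compute $q_0$, and we do not decide
whether $q=7$ is the only exception.

Beyond elementary algebraic geometry, the upper bounds use three
external results: Wiebe's determinant lemma, the Lang--Weil estimate, and
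the absence of nontrivial \'etale covers of a smooth quadric with
finitely many points removed. Each is stated where it is needed. Only the
first is needed for Theorem~\ref{main:explicit}. No computation is used.

We first record the moment and incidence identities and prove
Theorem~\ref{main:explicit}. We next treat surfaces of bounded degree and
show that the holes form a union of lines up to an error of $o(q^2)$
points. The last two sections remove this error and finish the proof by a
count on a regulus.


\section{Hole sets: moments and incidence identities}\label{sec:identities}

Let $K$ be an algebraic closure of $\F_q$. Points, lines, and planes are
those of $\PG(3,q)$, unless they are called \emph{geometric}, in which
case they are defined over $K$. Curves and surfaces are reduced varieties
over $K$, and irreducibility is meant over $K$. A line is also regarded
as a curve and, through its pencil of planes, as a line of the dual space.

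An irreducible curve other than a line of $\PG(3,q)$ lies in at most one
plane. Intersecting it with a pencil which avoids that plane, we see that
every curve of degree $c$ contains at most $c(q+1)$ points.

For a function $g$ on the points and a set $A$, write
$g(A)=\sum_{x\in A}g(x)$. Norms and inner products use counting measure.
A \emph{line sum} is a function $g=\sum_\ell c_\ell1_\ell$ with integer
coefficients. Its \emph{degree} is $\gamma=\sum_\ell c_\ell$, so that
$\sum_xg(x)=\gamma(q+1)$. Its \emph{dual} is the function
$g^*(H)=\sum_{\ell\subset H}c_\ell$ on planes. This is the line sum with
the same coefficients in the dual space.

\begin{lemma}[Incidence identities]\label{lem:incidence}
Let $g$ be a line sum of degree $\gamma$. For all planes $H$, points $x$,
and lines $\ell$,
\begin{equation}\label{eq:three}
 g(H)=\gamma+qg^*(H),\qquad
 \sum_{H\ni x}g^*(H)=\gamma+qg(x),\qquad
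 \sum_{H\supset\ell}g^*(H)=g(\ell).
\end{equation}
In particular $g^*$ depends only on $g$. Moreover $\|g^*\|_2=\|g\|_2$,
and every real function $\varphi$ on the points satisfies
\begin{equation}\label{eq:weighted}
 \sum_Hg^*(H)\varphi(H)=\gamma\sum_x\varphi(x)+q\langle g,\varphi\rangle.
\end{equation}
\end{lemma}
\begin{proof}
It suffices to check \eqref{eq:three} for the indicator of a line. The
first identity says that a plane contains one or all of its points, and
the second is dual to the first. The third says that two lines have as
many common planes as common points. This also shows that duality
preserves inner products. To obtain \eqref{eq:weighted}, multiply the
second identity by $\varphi(x)$ and sum over $x$.
\end{proof}

Choose a geometric plane containing no point of $\PG(3,q)$, and identify
its complement with $K^3$. We can then evaluate polynomials in three
variables at all points of $\PG(3,q)$. Write $V(U)$ for the zero set of a
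polynomial $U$.

Call a finite set $W\subset K^n$ \emph{$r$-balanced} if there are nonzero
weights $w_x\in K$ such that
\[
 \sum_{x\in W}w_xF(x)=0\qquad\text{whenever }\deg F\le r.
\]
This is the Cayley--Bacharach condition; see \cite{EGH}. Multiplying the
weights by $U(x)$ shows that $W\setminus V(U)$ is then
$(r-\deg U)$-balanced.

\begin{lemma}[Vanishing moments]\label{lem:moments}
The support of a line sum with values in $\{-1,0,1\}$ is
$(q-1)$-balanced.
\end{lemma}
\begin{proof}
Represent each point $x$ by a vector $\tilde x\in\F_q^4$. If $F$ is a
form of degree $q-1$ over $K$, then $F(\tilde x)$ does not depend on this
choice. On a line, $F$ restricts to a binary form
$\sum_ia_is^{q-1-i}t^i$. Its values at $(1,t)$, $t\in\F_q$, sum to
$-a_{q-1}$, and its value at $(0,1)$ is $a_{q-1}$. Hence
$\sum_xg(x)F(\tilde x)=0$ for every line sum $g$. If $L$ is the equation
of the chosen plane at infinity, take $w_x=g(x)L(\tilde x)^{q-1}$.
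\end{proof}

The identity in this proof is a standard orthogonality relation for
generalized Reed--Muller codes \cite{DGM}.

From now on $\cS$ is a partial spread of deficiency $\delta$, with
\[
 1\le\delta\le q-1,
\]
and $Z$ is its set of holes. Thus $|Z|=\delta(q+1)<q^2$. Fix any spread
$\cS_0$. Then
\[
 1_Z=\sum_{\ell\in\cS_0}1_\ell-\sum_{\ell\in\cS}1_\ell
\]
is a line sum of degree $\delta$, so $Z$ is $(q-1)$-balanced. By
\eqref{eq:three}, every plane contains exactly one line of $\cS_0$. The
dual of $1_Z$ is therefore the indicator of the set $Z^*$ of planes
containing no line of $\cS$. We call these planes \emph{rich}, and the
others \emph{poor}. Since $Z^*$ is the set of holes of $\cS$ in the dual
space, every result about $Z$ also applies to $Z^*$.

The identities \eqref{eq:three} now give the following familiar facts. A
rich plane has $q+\delta$ holes and a poor plane has $\delta$. A hole
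lies on $q+\delta$ rich planes, and any other point lies on $\delta$. A
line with $m$ holes lies on exactly $m$ rich planes. In particular, every
line in a rich plane contains a hole. A line not contained in $Z$ lies in
a poor plane, and so has at most $\delta$ holes.

\begin{lemma}[Incidence bound for curves]\label{lem:curvebound}
If $C$ is an irreducible curve of degree $c$ and is not a line of
$\PG(3,q)$, then
\[
 |Z\cap C|\le\frac{c\,\delta(q+1)}{\delta+q-1}\le\frac{c(q+1)}2.
\]
\end{lemma}
\begin{proof}
Put $n=|Z\cap C|$. By \eqref{eq:weighted},
$\sum_{H\in Z^*}|Z\cap C\cap H|=(\delta+q)n$. At most one plane contains
$C$, and each other plane meets it in at most $c$ points. Thus
$(\delta+q)n\le c\,\delta(q+1)+n$. The second inequality uses
$\delta\le q-1$.
\end{proof}


\section{Balanced sets and the exclusion of small deficiency}

\subsection{A curve through a balanced set}

For $A\subset K^n$, let $h_A(j)$ be the dimension of the space of
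functions on $A$ given by polynomials of degree at most $j$, with
$h_A(-1)=0$. If $W$ is $r$-balanced, these spaces for $j$ and $r-j$ are
orthogonal under the nondegenerate form defined by the weights. Hence
\begin{equation}\label{eq:orthogonal}
 h_W(j)+h_W(r-j)\le|W|.
\end{equation}

We use Wiebe's lemma \cite{Wiebe} in the following form. Let $R$ be a
regular local ring of dimension $n$ with maximal ideal
$\mathfrak m=(t_1,\ldots,t_n)$. If the elements $F_i=\sum_ja_{ij}t_j$,
$1\le i\le n$, generate an $\mathfrak m$-primary ideal, then
$\det(a_{ij})$ does not belong to that ideal.

\begin{lemma}[No isolated zeros]\label{lem:isolated}
Let $W\subset K^n$ be $r$-balanced. Suppose $F_1,\ldots,F_n$ vanish on
$W$ and have degrees at most $d_1,\ldots,d_n$, where $\sum_id_i\le r+n$.
Then no element of $W$ is an isolated common zero of the $F_i$.
\end{lemma}
\begin{proof}
Write $F_i(x)-F_i(y)=\sum_jA_{ij}(x,y)(x_j-y_j)$ with
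$\deg A_{ij}\le d_i-1$, and put $\Delta=\det(A_{ij})$. Its degree is at
most $r$, so
\begin{equation}\label{eq:bezoutian}
 \sum_{y\in W}w_y\Delta(x,y)=0
\end{equation}
as a polynomial in $x$. For $y\in W$ we have $F_i(y)=0$, and Cramer's
rule gives $(x_j-y_j)\Delta(x,y)\in(F_1,\ldots,F_n)$ for every $j$.

Fix $z\in W$, and let $J$ be the ideal generated by the $F_i$ in the
local ring at $z$. If $y\ne z$, some $x_j-y_j$ is a unit there, so
$\Delta(x,y)\in J$. By \eqref{eq:bezoutian}, also $\Delta(x,z)\in J$.
If $z$ were an isolated zero, this would contradict Wiebe's lemma.
\end{proof}

\begin{lemma}[The curve lemma]\label{lem:curve}
Let $W\subset K^3$ be nonempty and $r$-balanced. Suppose that coprime
polynomials $F_1,F_2$ of degrees at most $d_1,d_2$ vanish on $W$. Put
$s=d_1+d_2$, and assume $2s\le r+6$. Then $W$ lies on a curve
$Y\subseteq V(F_1)\cap V(F_2)$ whose degree $e\le d_1d_2$ satisfies
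\begin{equation}\label{eq:curve}
 |W|\ge2h_W(s-3)+e(r+6-2s).
\end{equation}
\end{lemma}
\begin{proof}
Put $k=r+3-s$, and let $I$ be the space of polynomials of degree at most
$k$ vanishing on $W$. Let $Y$ be the union of those components of the
curve $V(F_1)\cap V(F_2)$ on which all of $I$ vanishes. Since $K$ is
infinite, some $F_3\in I$ vanishes identically on none of the other
components. An element of $W\setminus Y$ would be an isolated zero of
$F_1,F_2,F_3$. Thus $W\subset Y$ by Lemma~\ref{lem:isolated}, and the
definition of $Y$ gives $h_Y(k)=h_W(k)$. The bound on $e$ is B\'ezout's.

A general geometric plane $\Pi$ meets $V(F_1)\cap V(F_2)$ in a finite
set, and meets $Y$ in a set $\Gamma$ of size $e$. We have
$h_\Gamma(j)=e$ for $j\ge s-2$. Otherwise $\Gamma$ would have a nonempty
$j$-balanced subset, contrary to Lemma~\ref{lem:isolated} in
$\Pi\cong K^2$. Multiplication by the equation of $\Pi$ is injective on
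polynomial functions on $Y$, and its image vanishes on $\Gamma$. Hence
$h_Y(j)\ge h_Y(j-1)+e$ for $j\ge s-2$. Summing up to $j=k$ gives
\[
 h_W(k)=h_Y(k)\ge h_W(s-3)+e(r+6-2s).
\]
Now apply \eqref{eq:orthogonal} with $j=s-3$.
\end{proof}

The principle that a small Cayley--Bacharach set lies on a curve of low
degree is classical; see Ellia and Peskine \cite{EP} for the plane.
Lemma~\ref{lem:isolated} is close to the interpolation results of Chardin
and Philippon \cite{CP}. We have included proofs to fix the numerical
ranges in every characteristic.

\begin{lemma}[Two coprime equations]\label{lem:coprime}
Let $W\subset K^3$ be finite, and suppose $k\ge1$ and
$h_W(k)<\binom{k+3}3$. There is a nonzero polynomial $G$ of degree at
most $6h_W(k)/k^2$ such that $W\setminus V(G)$ is empty or is
annihilated by two coprime polynomials of degree at most $k$. If
$h_W(k)<\binom{k+2}2$, then $G$ is constant.
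\end{lemma}
\begin{proof}
Let $I\ne0$ be the space of polynomials of degree at most $k$ vanishing
on $W$. Let $G$ be their greatest common divisor, of degree $a$. Then
$\dim I\le\binom{k-a+3}3$, so
\[
 h_W(k)\ge\sum_{i=k-a+1}^k\binom{i+2}2
 \ge\frac a{k+1}\binom{k+3}3\ge\frac{ak^2}6.
\]
This gives both assertions about $a$. The polynomials in $I/G$ vanish on
$W\setminus V(G)$ and have no common factor. Take a nonzero one, and then
a second which is divisible by no irreducible factor of the first.
\end{proof}

\begin{corollary}\label{cor:small}
A nonempty $(q-1)$-balanced set $W\subset K^3$ with $4\sqrt{|W|}\le q+1$
lies on a curve whose degree $e$ satisfies
$e\bigl(q+5-4\sqrt{|W|}\bigr)\le|W|$.
\end{corollary}
\begin{proof}
Put $k=\lfloor\sqrt{|W|}\rfloor$. The hypothesis gives $q\ge3$ and
$2k\le q-1$. By \eqref{eq:orthogonal},
$h_W(k)\le|W|/2<\binom{k+2}2$. Apply Lemma~\ref{lem:coprime}, and then
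Lemma~\ref{lem:curve} with $s=2k$.
\end{proof}

\subsection{A linear bound for every field}

\begin{proof}[Proof of Theorem~\ref{main:explicit}]
Otherwise there is a maximal partial spread with
$1\le\delta\le(q+1)/18$. Its hole set contains no line, so each line has
at most $\delta$ holes. Joining two holes shows that $\delta\ge2$.
Together with Lemma~\ref{lem:curvebound}, this shows that every curve of
degree $e$ has at most $e\delta$ holes. Hence a curve containing $Z$ has
degree $e\ge q+1$.

Since $|Z|\le(q+1)^2/18$, Corollary~\ref{cor:small} applies and gives
\[
 \delta=\frac{|Z|}{q+1}\ge q+5-4\sqrt{|Z|}
 >\Bigl(1-\frac4{\sqrt{18}}\Bigr)(q+1)>\frac{q+1}{18},
\]
a contradiction.
\end{proof}


\section{Holes on surfaces of bounded degree}\label{sec:surfaces}

Asymptotic notation now refers to $q\to\infty$ through prime powers. All
estimates are uniform in the characteristic and in the partial spread.
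When a surface is involved they may depend on its degree, but not
otherwise on the surface.

For a set of points $A$, put
\[
 \rho(A)=\min_{\cL}\Bigl\|1_A-\sum_{\ell\in\cL}1_\ell\Bigr\|_1,
\]
where $\cL$ runs over finite families of lines. Repetitions are allowed,
but a minimizing family has none, since deleting a repeated line
decreases the norm. Clearly $\rho(A)\le|A|$ and
\[
 \rho(A\cup B)\le\rho(A)+\rho(B)+|A\cap B|.
\]
The aim of this section and the next is to prove $\rho(Z)=o(q^2)$.

\subsection{Reduction to one surface}

\begin{proposition}\label{prop:offsurface}
Fix $0<\varepsilon\le1/10$. For all large $q$ there is a nonzero
polynomial $G$ of degree at most $6/\varepsilon^2$ such that
$\rho(Z\setminus V(G))\le10\varepsilon q^2$.
\end{proposition}
\begin{proof}
Apply Lemma~\ref{lem:coprime} to $Z$ with $k=\lceil\varepsilon q\rceil$,
and put $W=Z\setminus V(G)$. We may assume that $W$ is nonempty. It is
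$(q-1-\deg G)$-balanced. By Lemma~\ref{lem:curve}, for large $q$ it lies
on a curve of degree $e$ with $(1-5\varepsilon)e(q+1)\le|W|$.

Let $\cL$ consist of the components which are lines of $\PG(3,q)$, and
let $u$ count the points of $W$ on none of them.
Lemma~\ref{lem:curvebound} gives $2u\le(e-|\cL|)(q+1)$. Therefore
\[
 \Bigl\|1_W-\sum_{\ell\in\cL}1_\ell\Bigr\|_1
 =2u+|\cL|(q+1)-|W|\le e(q+1)-|W|\le10\varepsilon|W|.\qedhere
\]
\end{proof}

It remains to study $Z\cap X$, where $X$ is an irreducible projective
surface of fixed degree $d$. We use the Lang--Weil estimate \cite{LW}:
an irreducible variety of dimension $n$, defined over $\F_q$ by a bounded
number of equations and inequations of bounded degree in a space of
bounded dimension, has $q^n+O(q^{n-1/2})$ rational points.

Call $X$ \emph{ruled} if it contains infinitely many geometric lines. In
that case these lines cover $X$. The next lemma is classical; compare
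\cite{Kollar}.

\begin{lemma}[Lines on a surface]\label{lem:lines}
If $X$ is not ruled, it contains $O(1)$ geometric lines. Suppose that $X$
is ruled, is not a cone, and has degree $d\ge3$. Then each geometric
point lies on $O(1)$ geometric lines of $X$, and some polynomial of
degree $O(1)$ vanishes wherever two of these lines meet, but does not
vanish on $X$.
\end{lemma}
\begin{proof}
In this proof all points and lines are geometric. The sets in question
are defined from the coefficients of $X$ by fixed first-order formulas.
Quantifier elimination for algebraically closed fields bounds their
complexity independently of the characteristic. It therefore suffices to
prove the assertions without the bounds.

A point on infinitely many lines of $X$ would make $X$ a cone. Thus, in
the second case, the lines of $X$ form a variety of dimension one.
Suppose that their intersection points are dense in $X$. Then there are
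irreducible one-parameter families $\mathcal F_1,\mathcal F_2$ of lines
of $X$, possibly equal, such that the meeting pairs are dense in
$\mathcal F_1\times\mathcal F_2$. Hence all these pairs meet. If
$\mathcal F_1$ contains three pairwise skew lines, the quadric through
them contains $\mathcal F_2$ and equals $X$. Otherwise, by
irreducibility, any two lines of $\mathcal F_1$ meet, and $X$ is a cone
or a plane. All three possibilities have been excluded.
\end{proof}

\begin{lemma}[Isolating a surface]\label{lem:isolate}
Let $d\ge3$, and let $G_0$ be a polynomial of degree $O(1)$ which does
not vanish on $X$. There is a multiple $U$ of $G_0$, of degree
$O(q^{2/3})$ and not vanishing on $X$, with the following properties. The
set $W=Z\setminus V(U)$ lies on $X$, contains all but $O(q^{5/3})$ points
of $Z\cap X$, and is $r$-balanced for $r=q-1-\deg U$.
\end{lemma}
\begin{proof}
Let $U_0$ be a nonzero polynomial of least degree vanishing on
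$Z\setminus X$. Counting coefficients gives $\deg U_0\le(6q^2)^{1/3}$. By
minimality, the equation of $X$ does not divide $U_0$. Take $U=G_0U_0$.
The set $X\cap V(U)$ lies on a curve of degree $O(q^{2/3})$, and so has
$O(q^{5/3})$ points.
\end{proof}

\subsection{Surfaces with few holes}

\begin{lemma}\label{lem:easy}
We have $|Z\cap X|=O(q)$ if $X$ is not defined over $\F_q$, or is a
plane, a cone, or an elliptic quadric.
\end{lemma}
\begin{proof}
In the first case the points of $X$ lie on its intersection with a
conjugate surface. Assume now that $X$ is defined over $\F_q$. A plane
has fewer than $2q$ holes.

If $X$ is a cone and not a plane, its vertex $v$ is unique and hence
rational. Every other hole of $X$ lies on a line $\ell\subset X$ through
$v$. Since $\ell$ has as many holes as rich planes, these holes number at
most the pairs $(\ell,H)$ with $H\supset\ell$ rich. Fewer than $2q$ rich
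planes pass through $v$, and each contains at most $d$ lines of $X$.

An elliptic quadric has $q^2+1$ points, at most $q+1$ of them in any
plane. Applying \eqref{eq:weighted} to its indicator gives
$\delta(q^2+1)+q|Z\cap X|\le\delta(q+1)^2$, so $|Z\cap X|\le2\delta$.
\end{proof}

\begin{lemma}[Surfaces which are not ruled]\label{lem:nonruled}
If $X$ is not ruled, then $|Z\cap X|=o(q^2)$.
\end{lemma}
\begin{proof}
Here $d\ge3$. Let $G_0$ be a product of linear polynomials vanishing on
the geometric lines of $X$, and take $W$ and $r$ from
Lemma~\ref{lem:isolate}. If the assertion fails, there is a sequence of
examples with $|W|=(\theta+o(1))q^2$, where $0<\theta\le1$.

We first show that $\theta\ge d/4$. Suppose not, and let $k$ be the least
degree of a polynomial vanishing on $W$ but not on $X$. For $j<k$,
\[
 h_W(j)=h_X(j)=\tfrac12dj^2+O(j+1).
\]
Apply \eqref{eq:orthogonal} with $j=\min(k-1,\lfloor r/2\rfloor)$. It
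gives $j\le(\sqrt{\theta/d}+o(1))q$. Since $\sqrt{\theta/d}<1/2$, we have
$j=k-1$, and $k\le(1/2-\eta)q$ for a fixed $\eta>0$.

Lemma~\ref{lem:curve}, with $s=d+k$, now places $W$ on a curve
$Y\subset X$ of degree $e\le dk$. As $s-3\ge k-1$, it also gives
\[
 |W|\ge dk^2+e(r-2k)-O(q)\ge e(r-k)-O(q)
 \ge\bigl(\tfrac12+\eta-o(1)\bigr)eq-O(q).
\]
But $W$ avoids the lines of $X$, so $|W|\le e(q+1)/2$ by
Lemma~\ref{lem:curvebound}. These inequalities force $e=O(1)$ and then
$|W|=O(q)$, a contradiction.

Thus either $d=3$ and $\theta\ge3/4$, or $d=4$ and $\theta=1$. By
\eqref{eq:weighted}, the mean of $|W\cap H|$ over the rich planes is
\begin{equation}\label{eq:mean}
 \frac{(\delta+q)|W|}{\delta(q+1)}\ge(2\theta-o(1))q.
\end{equation}
There are at least $|W|$ rich planes, each with fewer than $2q$ holes.
We may therefore ignore the $O(q)$ planes which contain a geometric line
of $X$. Every other plane meets $X$ in an irreducible curve, with at most
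$q+O(\sqrt q)$ points, or in two irreducible conics. The second
alternative requires $d=4$, so \eqref{eq:mean} excludes $d=3$.

If $d=4$, it follows that some rich plane $H$ contains two conics with
$(2-o(1))q$ holes on them and $o(q)$ holes off them. Both conics are then
defined over $\F_q$. Every line of $H$ contains a hole, so all but
$o(q^2)$ lines of $H$ contain a point of one of the conics. Each conic
accounts for $q^2/2+O(q)$ lines. Joining a point of one to a point of the
other produces at least $q^2/4-O(q)$ lines counted for both. Hence only
$3q^2/4+O(q)$ lines are accounted for, a contradiction.
\end{proof}

The threshold $\theta=d/4$ is the one familiar from Reider's method
\cite{Reider}. Inequality \eqref{eq:curve} reaches it here without a
hypothesis on the characteristic.

\subsection{Ruled surfaces of degree at least three}

\begin{lemma}\label{lem:ruled}
If $X$ is ruled and $d\ge3$, then $\rho(Z\cap X)=O(q^{5/3})$.
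\end{lemma}
\begin{proof}
By Lemma~\ref{lem:easy} we may assume that $X$ is defined over $\F_q$ and
is not a cone. Take $G_0$ from Lemma~\ref{lem:lines}, and take $U,W,r$
from Lemma~\ref{lem:isolate}. Let $\cR$ be the set of lines of $\PG(3,q)$
in $X$ on which $U$ is not identically zero.

There are $q^2+O(q^{5/3})$ points in $X\setminus V(U)$. Each lies on a
unique geometric line of $X$, which is therefore rational and belongs to
$\cR$. Each line of $\cR$ has $q+O(q^{2/3})$ such points. Hence
$n=|\cR|=q+O(q^{2/3})$. Lines of $\cR$ meet only at zeros of $U$, so each
meets $O(q^{2/3})$ others.

Fix $\lambda\in\cR$, and put $j=\max(0,n-1-r)=O(q^{2/3})$. Choose $j$
disjoint triples $\mu_1,\mu_2,\mu_3$ in $\cR$ such that
$\lambda,\mu_1,\mu_2,\mu_3$ are pairwise skew and $\mu_3$ is not on the
quadric through $\lambda,\mu_1,\mu_2$. That quadric contains at most $2d$
lines of $X$, so only $O(q^{2/3})$ lines are forbidden at each choice.
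The quadric through such a triple does not contain $\lambda$.

Let $B$ be the product of the equations of these $j$ quadrics and, for
each other line of $\cR$ meeting $\lambda$, of a plane containing that
line but not $\lambda$. Then $B$ has degree $O(q^{2/3})$ and is not
identically zero on $\lambda$. The unused lines of
$\cR\setminus\{\lambda\}$ are skew to $\lambda$. If there are $s$ of
them, then
\[
 \deg B+s=n-1-j\le r,\qquad s=q+O(q^{2/3}).
\]

Put $A=(W\cap\lambda)\setminus V(B)$, and suppose $1\le|A|\le s+1$. Fix
$x\in A$. Through each unused line choose a plane meeting $\lambda$ in a
point other than $x$, so that every point of $A\setminus\{x\}$ occurs.
The product of $B$ and the equations of these planes has degree at most
$r$, and vanishes at all points of $W$ except $x$. This is impossible,
since $W$ is $r$-balanced.

Consequently each $\lambda\in\cR$ has either $O(q^{2/3})$ or
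$q-O(q^{2/3})$ points of $W$. The lines of the second kind show that
$\rho(W)=O(q^{5/3})$.
\end{proof}


\section{Hyperbolic quadrics: a bilinear estimate}

The saving in Lemma~\ref{lem:ruled} came from covering three lines by a
quadric which misses a fourth. This is impossible within a regulus. For a
hyperbolic quadric we use instead the incidence identity with a signed
test function.

We need the following fact from \cite[Expos\'es X and XI]{SGA}: a smooth
quadric surface over $K$, with finitely many points removed, has no
connected finite \'etale cover of degree greater than one. It follows
from purity of the branch locus and the simple connectedness of
$\mathbb P^1\times\mathbb P^1$. The use of Cauchy--Schwarz and fibre
products below follows the pattern of Tao's algebraic regularity lemma
\cite{Tao}.

Let $Q$ be a hyperbolic quadric, and let $Q^\vee$ be the quadric of its
tangent planes.

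\begin{lemma}\label{lem:bilinear}
Let $T\ne Q^\vee$ be a smooth quadric over $\F_q$ in the dual space. If
$\varphi$ is a real function supported on $Q$, with $|\varphi|\le2$ and
$\sum_x\varphi(x)=0$, then
\[
 \sum_{H\in T}\varphi(H)^2=O(q^{15/4}).
\]
\end{lemma}
\begin{proof}
The planes of $T$ are the tangent planes of a smooth quadric
$Q'=\{f=0\}\ne Q$. The polar form $b(x,y)=f(x+y)-f(x)-f(y)$ is
nondegenerate in every characteristic. Put
\[
 D(x,y)=b(x,y)^2-4f(x)f(y).
\]
The geometric planes of $T$ through $x$ and $y$ correspond to the zeros
of $f$ on $\langle x,y\rangle^\perp$. There are exactly two when
$D(x,y)\ne0$, and at most two unless $x=y$ or the line $xy$ lies on $Q'$.
For each geometric point $x$, the form $D(x,\cdot)$ is nonzero and
defines a cone or a double plane. It therefore cuts a curve $\Gamma_x$ of
degree at most four on $Q$.

For points $x,y\in Q$, let $N(x,y)$ count the planes of $T$ through both.
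Put $\kappa=N-1$ where $D\ne0$, and $\kappa=0$ elsewhere. There are
$O(q^3)$ pairs with $D=0$. Only $O(q^2)$ of them have $N>2$, since this
requires $x=y$ or $x,y\in Q\cap Q'$, and always $N=O(q)$. As $\varphi$
has sum zero,
\[
 \sum_{H\in T}\varphi(H)^2=\sum_{x,y}\varphi(x)\varphi(y)\kappa(x,y)+O(q^3).
\]
By Cauchy--Schwarz, the square of the sum on the right is at most
\begin{equation}\label{eq:CS}
 O(q^2)\sum_{x,x'\in Q}\Bigl|\sum_{y\in Q}\kappa(x,y)\kappa(x',y)\Bigr|.
\end{equation}

Let $C_x$ be the curve of geometric planes of $T$ through $x$. For all
but $O(q)$ points $x\in Q$ it is a smooth conic not contained in
$Q^\vee$. Indeed, it is smooth when $x\notin Q'$, it determines $x$, and
$T\cap Q^\vee$ contains at most two conics. For such $x$, the variety
\[
 E_x=\{(y,H):y\in Q\setminus\Gamma_x,\ H\in C_x,\ y\in H\}
\]
is an \'etale double cover of $Q\setminus\Gamma_x$. It is irreducible,
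because it is open in a divisor of $Q\times C_x$ whose fibres over $C_x$
are conics, almost all of them smooth.

Given $x$, all but $O(q)$ points $x'\in Q$ make
$\Gamma_x\cap\Gamma_{x'}$ finite. To see this, choose a geometric point
$y$ on each component of $\Gamma_x$ and require $x'\notin\Gamma_y$. For
such a pair, with both covers irreducible, the fibre product of $E_x$ and
$E_{x'}$ over $Q\setminus(\Gamma_x\cup\Gamma_{x'})$ is irreducible.
Otherwise the two double covers would be isomorphic there, and would glue
to a connected \'etale double cover of
$Q\setminus(\Gamma_x\cap\Gamma_{x'})$.

By Lang--Weil, each of $1$, $N(x,y)$, $N(x',y)$, and $N(x,y)N(x',y)$ has
sum $q^2+O(q^{3/2})$ over $y\in Q\setminus(\Gamma_x\cup\Gamma_{x'})$.
Hence the inner sum in \eqref{eq:CS} is $O(q^{3/2})$ for all but $O(q^3)$
pairs, and it is $O(q^2)$ for every pair. Thus \eqref{eq:CS} is
$O(q^{15/2})$.
\end{proof}

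\begin{lemma}\label{lem:hyperbolic}
We have $\rho(Z\cap Q)=o(q^2)$.
\end{lemma}
\begin{proof}
Use the two reguli to index the points of $Q$ by pairs $(\lambda,\mu)$,
and regard $z=1_{Z\cap Q}$ as a square matrix. Let $\varphi$ be obtained
from $z$ by subtracting its row means and column means and adding its
overall mean, and extend $\varphi$ by zero off $Q$. Then $|\varphi|\le2$,
the sum of $\varphi$ on each line of $Q$ is zero, and
$\langle1_Z,\varphi\rangle=\|\varphi\|_2^2$. By \eqref{eq:weighted},
\begin{equation}\label{eq:energy}
 q\|\varphi\|_2^2=\sum_{H\in Z^*}\varphi(H).
\end{equation}

Fix $\varepsilon$ and apply Proposition~\ref{prop:offsurface} to $Z^*$.
Let $T_1,\ldots,T_m$ be the hyperbolic quadrics among the components of
the resulting surface. Lemmas~\ref{lem:easy}, \ref{lem:nonruled}, and
\ref{lem:ruled} cover all other components, and two components share
$O(q)$ points. For large $q$ we therefore have
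\[
 1_{Z^*}=\sum_{\ell\in\cL}1_\ell^*+\sum_{i=1}^m1_{Z^*\cap T_i}+\psi,
 \qquad\|\psi\|_1\le11\varepsilon q^2,
\]
for some family $\cL$. Comparing total masses gives $|\cL|=O(q)$.

Substitute this in \eqref{eq:energy}. A line $\ell$ contributes
$\sum_{H\supset\ell}\varphi(H)=q\varphi(\ell)=O(q)$. The tangent plane
$H$ at $x\in Q$ has $\varphi(H)=-\varphi(x)$, so a quadric $T_i=Q^\vee$
contributes $O(q^2)$. Any other $T_i$ contributes $O(q^{23/8})$, by
Lemma~\ref{lem:bilinear} and Cauchy--Schwarz. Finally
$|\varphi(H)|\le2(2q+1)\le5q$ for every plane, so $\psi$ contributes at
most $55\varepsilon q^3$. Since $\varepsilon$ is arbitrary,
$\|\varphi\|_2^2=o(q^2)$.

The matrices $z$ and $\varphi$ have the same alternating sum on the
corners of any rectangle. This sum is an integer, and its mean square is
$o(1)$. Hence there is a position $(\lambda_0,\mu_0)$ such that
\[
 z(\lambda,\mu)=z(\lambda,\mu_0)+z(\lambda_0,\mu)-z(\lambda_0,\mu_0)
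\]
with $o(q^2)$ exceptions. If $z(\lambda,\mu_0)$ and $z(\lambda_0,\mu)$
both differ from $z(\lambda_0,\mu_0)$, the right side is $2$ or $-1$, and
the position is exceptional. One of these two functions therefore equals
$z(\lambda_0,\mu_0)$ outside $o(q)$ arguments. It follows that $z$
agrees, outside $o(q^2)$ points, with the indicator of a union of lines
in one regulus.
\end{proof}

\begin{proposition}[Approximation by lines]\label{prop:approx}
We have $\rho(Z)=o(q^2)$.
\end{proposition}
\begin{proof}
Fix $\varepsilon$ and take $G$ from Proposition~\ref{prop:offsurface}. By
Lemmas~\ref{lem:easy}, \ref{lem:nonruled}, \ref{lem:ruled}, and
\ref{lem:hyperbolic}, every component $X$ of $V(G)$ has
$\rho(Z\cap X)=o(q^2)$. Two components share $O(q)$ points. Thus
$\rho(Z)\le10\varepsilon q^2+o(q^2)$, and $\varepsilon$ is arbitrary.
\end{proof}


\section{An exact decomposition into lines}

Proposition~\ref{prop:approx} cannot distinguish deficiency $q-1$ from
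deficiency $q-2$. However, the error in that proposition is itself a line
sum. We can therefore apply the moment and incidence identities to it a
second time.

\begin{lemma}[Descent on a curve]\label{lem:descent}
Let $q>5$, and let $\Lambda$ be a set of lines. Let $Y$ and $Y^*$ be
curves of degree at most $q/5$, in the space and its dual respectively.
Suppose that, for each curve, the components which are lines of
$\PG(3,q)$ are exactly the members of $\Lambda$. If a line sum $g$ is
supported on $Y$, its dual is supported on $Y^*$, and $\|g\|_2\le q/2$,
then $g$ is an integer combination of the $1_\ell$ with $\ell\in\Lambda$.
\end{lemma}
\begin{proof}
We use induction on the integer $\|g\|_2^2$. Suppose $g\ne0$. The
statement is self-dual, so we may assume $\|g^*\|_1\le\|g\|_1=L$. Let $W$
be the support of $g$, and let $\varphi$ be the sign of $g$. If $\gamma$
is the degree of $g$, then \eqref{eq:weighted} reads
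\[
 qL=\sum_Hg^*(H)\varphi(H)-\gamma\varphi(W).
\]
Here $|\gamma|\le L/(q+1)$ and $|W|\le q(q+1)/5$, so the last term has
absolute value at most $qL/5$.

Partition $W$ into sets $W_i\subset C_i$, where the $C_i$ are the
components of $Y$, and write $\varphi(H)=\sum_i\varphi(W_i\cap H)$. The
pairs $(H,i)$ with $C_i\not\subset H$ contribute at most
$\|g^*\|_1\deg Y\le qL/5$. The other pairs must therefore satisfy
\[
 \sum_i\varphi(W_i)\sum_{H\supset C_i}g^*(H)\ge\frac{3qL}5.
\]
Since $g$ is integer-valued, $\sum_i|W_i|\le L$. Hence some inner sum has
absolute value at least $3q/5$. If $C_i\notin\Lambda$, that sum has at
most one term, of absolute value at most $\|g^*\|_2\le q/2$. So $C_i$ is
a line $\ell\in\Lambda$, and \eqref{eq:three} gives
$|g(\ell)|\ge3q/5>(q+1)/2$. For the appropriate sign,
\[
 \|g\mp1_\ell\|_2^2=\|g\|_2^2-2|g(\ell)|+q+1<\|g\|_2^2,
\]
and $g\mp1_\ell$ satisfies the same hypotheses.
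\end{proof}

Call a line \emph{long} if it has at least $9(q+1)/10$ holes. For large
$q$, the plane occupancies show that a rich plane contains at most two
long lines, and a poor plane at most one. Dually, a hole lies on at most
two long lines, and any other point on at most one.

\begin{proposition}\label{prop:exact}
For large $q$ there are disjoint sets of lines $\cP$ and $\cN$ such that
\begin{equation}\label{eq:exact}
 1_Z=\sum_{\ell\in\cP}1_\ell-\sum_{\mu\in\cN}1_\mu,
\end{equation}
where $|\cN|=o(q)$ and all but $o(q)$ lines of $\cP$ are long.
\end{proposition}
\begin{proof}
Take a family attaining $\rho(Z)$. Each of its lines which is not long
contributes at least $(q+1)/10$ to the error outside $Z$. By
Proposition~\ref{prop:approx} there are $o(q)$ such lines. Deleting them
leaves a set $\cL$ of long lines for which
\[
 g=1_Z-\sum_{\ell\in\cL}1_\ell
\]
has $\|g\|_1=o(q^2)$. By the remarks on long lines, $g$ and $g^*$ take
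values in $\{-1,0,1\}$. Their supports have the same size
$\|g\|_2^2=o(q^2)$, and are $(q-1)$-balanced by Lemma~\ref{lem:moments}.
If $g=0$ we are done. Otherwise Corollary~\ref{cor:small} places each
support on a curve of degree $o(q)$.

Let $\Lambda$ be the set of lines of $\PG(3,q)$ occurring as components
of either curve, and add these lines to both curves. The degrees remain
$o(q)$. Lemma~\ref{lem:descent} gives
$g=\sum_{\ell\in\Lambda}c_\ell1_\ell$. As $|\Lambda|=o(q)$, each
$\ell\in\Lambda$ has a point on no other member of $\Lambda$. Evaluating
there gives $c_\ell\in\{-1,0,1\}$. If also $\ell\in\cL$, then
$c_\ell\le0$, because $g\le0$ on $\ell$. Adding back the lines of $\cL$
proves \eqref{eq:exact}.
\end{proof}


\section{\texorpdfstring{The Bruen--Thas conjecture in $\PG(3,q)$}
{The Bruen--Thas conjecture in PG(3,q)}}

\begin{proof}[Proof of Theorems~\ref{main:BT} and~\ref{main:extremal}]
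Let $q$ be large, and let $\cS$ be a maximal partial spread with
$\delta\le q-1$. Then $Z$ is nonempty and contains no line. Put
$t=q+1-\delta\ge2$. We show that $t=2$ and determine $Z$.

Take the decomposition \eqref{eq:exact} and put $\nu=|\cN|$. Comparing
total masses gives $|\cP|=\delta+\nu$. We have $\nu\ge1$, since $Z$
contains no line. Because $1_Z\ge0$, every point of a line $\mu\in\cN$
lies on a line of $\cP$. Thus $\mu$ meets at least $q+1$ lines of $\cP$,
and misses at most $\nu-t$. In particular $\nu\ge t$.

Any two lines of $\cN$ are therefore met by $q-o(q)$ common long lines.
They must be skew. Otherwise each of these long lines would pass through
their common point or lie in their common plane, which allows at most
four.

Suppose first that $\nu\ge3$. Let $\cR$ be the regulus of transversals of
three lines of $\cN$, and let $\cR'$ be the opposite regulus. All but
$o(q)$ lines of $\cP$ belong to $\cR$. Every line of $\cN$ meets at least
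three of these, so $\cN\subseteq\cR'$. Put
\[
 a=|\cR\setminus\cP|,\qquad s=|\cP\setminus\cR|=a+\nu-t.
\]
If $a=0$, each line of $\cR'\setminus\cN$ would lie in $Z$. Hence
$a\ge1$.

The lines of $\cR\setminus\cP$ meet those of $\cN$ in $a\nu$ points, all
of which must be covered by $\cP\setminus\cR$. The $\nu$ points on one
line of $\cR\setminus\cP$ require different lines. Thus $s\ge\nu$, that
is, $a\ge t$. A line of $\cP\setminus\cR$ contains at most two of the
$a\nu$ points if it is not on the quadric of $\cR$, and contains none if
it belongs to $\cR'$. Therefore $a\nu\le2s$, or equivalently
\[
 (a-2)(\nu-2)\le4-2t.
\]
Since $a\ge t\ge2$ and $\nu\ge3$, we conclude that $a=t=2$ and $s=\nu$.
The two reguli cover the same points, so \eqref{eq:exact} becomes
\[
 1_Z=\sum_{\ell\in\cR'\setminus\cN}1_\ell
     +\sum_{\ell\in\cP\setminus\cR}1_\ell
     -\sum_{\mu\in\cR\setminus\cP}1_\mu,
\]
with $q+1$ positive terms and two negative terms. If instead $\nu=2$,
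then $t=2$ and \eqref{eq:exact} already has this form.

In both cases $\delta=q-1$ and
\[
 1_Z+1_{\mu_1}+1_{\mu_2}=\sum_{i=1}^{q+1}1_{\ell_i},
\]
where $\mu_1,\mu_2$ are skew and differ from every $\ell_i$. The $q+1$
lines $\ell_i$ cover $\mu_j$, and each meets it at most once. Hence each
meets it, and the right side equals one on $\mu_j$. The left side is then
at most one everywhere, so the $\ell_i$ are pairwise skew. This proves
Theorem~\ref{main:extremal}.

A partial spread with more than $q^2-q+2$ lines which lies in no spread
would extend to a maximal one with $\delta\le q-2$, which we have
excluded. The examples of \cite{Bruen,BT,Freeman} attain $q^2-q+2$. This
proves Theorem~\ref{main:BT}.
\end{proof}

\subsection{Comparison with the blocking set argument}

The argument of Bruen examines one rich plane at a time, and uses only
the plane intersection numbers of the holes. For square $q$ those numbers
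cannot give more than $\delta\ge\sqrt q+1$, because of the Baer
subgeometry. Lemma~\ref{lem:moments} contains further information. Over a
prime field it follows from the congruence $|Z\cap H|\equiv\delta\pmod q$,
since the $(q-1)$st powers of linear forms span all forms of that degree.
Over other fields they do not, and the lemma uses the lines of the
partial spread. For example, $3\sqrt q-2$ planes cover all but one point
of a Baer subgeometry, so it is not $(q-1)$-balanced when $q\ge9$.

As in \cite{FI}, the moments must be combined with integer counts.
Lemma~\ref{lem:curve} produces a curve with almost $q$ holes per unit of
degree, while Lemma~\ref{lem:curvebound} allows at most about $q/2$ on
any component other than a line. This comparison is explicit, and by
itself gives Theorem~\ref{main:explicit}. The surfaces of bounded degree
arise only when $\delta$ is comparable with $q$, and it is their
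treatment which leaves $q_0$ unspecified.

\begin{thebibliography}{99}

\bibitem{Blokhuis}
A.~Blokhuis, On the size of a blocking set in $\PG(2,p)$,
\emph{Combinatorica} 14 (1994), 111--114.

\bibitem{BBW}
A.~Blokhuis, A.~E. Brouwer, and H.~A. Wilbrink, Blocking sets in
$\PG(2,p)$ for small $p$, and partial spreads in $\PG(3,7)$,
\emph{Adv. Geom.}, special issue (2003), S245--S253.

\bibitem{BM}
A.~Blokhuis and K.~Metsch, On the size of a maximal partial spread,
\emph{Des. Codes Cryptogr.} 3 (1993), 187--191.

\bibitem{Bruen}
A.~A. Bruen, Partial spreads and replaceable nets,
\emph{Canad. J. Math.} 23 (1971), 381--391.

\bibitem{BT}
A.~A. Bruen and J.~A. Thas, Partial spreads, packings and Hermitian
manifolds in $\PG(3,q)$, \emph{Math. Z.} 151 (1976), 207--214.

\bibitem{CP}
M.~Chardin and P.~Philippon, R\'egularit\'e et interpolation,
\emph{J. Algebraic Geom.} 8 (1999), 471--481.

\bibitem{DGM}
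P.~Delsarte, J.-M. Goethals, and F.~J. MacWilliams, On generalized
Reed--Muller codes and their relatives,
\emph{Inform. and Control} 16 (1970), 403--442.

\bibitem{DLZ}
H.~Deng, W.~Li, and W.~Zhang, The strong cylinder conjecture and
R\'edei's factorization conjecture in three dimensions, arXiv:2611.11414.

\bibitem{EGH}
D.~Eisenbud, M.~Green, and J.~Harris, Cayley--Bacharach theorems and
conjectures, \emph{Bull. Amer. Math. Soc.} 33 (1996), 295--324.

\bibitem{EP}
Ph.~Ellia and C.~Peskine, Groupes de points de $\mathbb P^2$: caract\`ere
et position uniforme, Lecture Notes in Math. 1417, Springer, 1990,
111--116.

\bibitem{FI}
S.~J. Ferguson and J.~Iosevich, Fuglede's conjecture holds in $\F_p^d$
for $p=2$, $d=8$ and $p=11$, $d=3$, arXiv preprint, October 2026.

\bibitem{Freeman}
J.~W. Freeman, Reguli and pseudo-reguli in $\PG(3,s^2)$,
\emph{Geom. Dedicata} 9 (1980), 267--280.

\bibitem{SGA}
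A.~Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}
(SGA~1), Lecture Notes in Math. 224, Springer, 1971.

\bibitem{Heden}
O.~Heden, A maximal partial spread of size $45$ in $\PG(3,7)$,
\emph{Des. Codes Cryptogr.} 22 (2001), 331--334.

\bibitem{HedenSurvey}
O.~Heden, A survey of the different types of vector space partitions,
arXiv:1103.1031.

\bibitem{HFMP}
O.~Heden, G.~Faina, S.~Marcugini, and F.~Pambianco, The maximal size of a
maximal partial spread in $\PG(3,9)$, 2010.

\bibitem{Kollar}
J.~Koll\'ar, Szemer\'edi--Trotter-type theorems in dimension $3$,
\emph{Adv. Math.} 271 (2015), 30--61.

\bibitem{LW}
S.~Lang and A.~Weil, Number of points of varieties in finite fields,
\emph{Amer. J. Math.} 76 (1954), 819--827.

\bibitem{Mesner}
D.~M. Mesner, Sets of disjoint lines in $\PG(3,q)$,
\emph{Canad. J. Math.} 19 (1967), 273--280.

\bibitem{MS}
K.~Metsch and L.~Storme, Partial $t$-spreads in $\PG(2t+1,q)$,
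\emph{Des. Codes Cryptogr.} 18 (1999), 199--216.

\bibitem{Reider}
I.~Reider, Vector bundles of rank $2$ and linear systems on algebraic
surfaces, \emph{Ann. of Math.} 127 (1988), 309--316.

\bibitem{Sziklai}
P.~Sziklai, The strong cylinder conjecture over prime fields,
arXiv:2611.12153.

\bibitem{Tao}
T.~Tao, Expanding polynomials over finite fields of large characteristic,
and a regularity lemma for definable sets,
\emph{Contrib. Discrete Math.} 10 (2015), 22--98.

\bibitem{Wiebe}
H.~Wiebe, \"Uber homologische Invarianten lokaler Ringe,
\emph{Math. Ann.} 179 (1969), 257--274.

\end{thebibliography}
\end{document}
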